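\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\Tr}{Tr}
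\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cox}{Cox}

\title{Lifting the Cox rings of Frobenius split Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear systems in projective families over a discrete valuation ring of residue characteristic $p$. We show that plurigenera twisted by an ample divisor are invariant when the special fiber is Gorenstein and globally $F$-regular. This holds in every dimension, in both equal and mixed characteristic. We deduce that the Cox ring of a smooth Frobenius split Fano variety is the reduction modulo $p$ of the Cox ring of a Fano variety in characteristic zero. In particular, every effective divisor on such a variety lifts to characteristic zero.
\end{abstract}

\section{Introduction}

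In this paper, we ask when every section of every line bundle on a family of Fano varieties extends from the special fiber. Over the complex numbers, de Fernex and Hacon \cite{dFH} showed that this always happens for $\bQ$-factorial terminal fibers, so that the Cox rings form a flat family. Their theorem belongs to the circle of ideas around Siu's invariance of plurigenera \cite{Siu}.

In residue characteristic $p$, invariance of plurigenera is false \cite{Suh,Brivio,Kollar}. The published positive results that we know of, such as \cite{EH,HW,BBS}, use the minimal model program and concern fibers of dimension at most three. We settle the problem in all dimensions when the special fiber is a smooth Frobenius split Fano variety, and for many singular fibers as well.

\subsection{Our results}

Our main result is the following extension theorem, proven in Sections \ref{sec:ext} and \ref{sec:comp}. A \emph{resolution} will always mean a projective birational morphism from a regular scheme. Resolutions exist for projective threefolds over a perfect field \cite{CP}.

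\begin{thm}\label{T:main}
Let $\cX$ be a flat projective scheme over a complete discrete valuation ring with perfect residue field of characteristic $p>0$. Suppose that the special fiber $X$ is a globally $F$-regular variety.
\begin{enumerate}
\item Suppose that $X$ is Gorenstein, or that $X$ has canonical singularities and admits a resolution. Then
\[H^0(\cX,mK_\cX+\cH)\to H^0(X,mK_X+\cH_X)\]
is surjective for every $m\geq1$ and every ample Cartier divisor $\cH$.
\item If $X$ is a Gorenstein Fano variety, then $H^0(\cX,\cD)\to H^0(X,\cD_X)$ is surjective for every Cartier divisor $\cD$ on $\cX$.
\item Suppose that $X$ is terminal and admits a resolution, and that a multiple of $-K_X$ defines a small birational morphism or an embedding. Then $H^0(\cX,\cD)\to H^0(X,\cD_X)$ is surjective for every Weil divisor $\cD$ on $\cX$.
\end{enumerate}
\end{thm}

No positivity is required of $\cD$, and $H^1(X,\cD_X)$ need not vanish. There are relative versions, which show that flips and flops with $F$-regular special fiber commute with specialization (Corollary \ref{C:flip}).

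Petrov's vanishing theorem \cite{Petrov} implies that a smooth Frobenius split Fano variety lifts to characteristic zero. Theorem \ref{T:main} shows that all of its linear systems lift with it.

\begin{thm}\label{T:cox}
Let $X$ be a smooth Frobenius split Fano variety over an algebraically closed field $k$ of characteristic $p>0$. Let $\cX$ be a smooth projective lift of $X$ over $W(k)$, with geometric generic fiber $X'$. Then $\Pic X=\Pic\cX=\Pic X'$, and the following hold.
\begin{enumerate}
\item The ring $\Cox(\cX)$ is flat over $W(k)$, with special fiber $\Cox(X)$ and geometric generic fiber $\Cox(X')$. Every effective divisor on $X$ lifts to $\cX$.
\item The effective and movable cones of $X$ equal those of $X'$, and are rational polyhedral. Every pseudoeffective line bundle on $X$ has a power with a nonzero section.
\item If $L$ is a line bundle on $X$ whose section ring is finitely generated, then $\Proj\bigoplus_nH^0(X,L^n)$ has a flat projective lift over $W(k)$.
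\end{enumerate}
\end{thm}

Part (2) is predicted by the minimal model program, since globally $F$-regular varieties are log Fano \cite{SS}. We use that program only in characteristic zero. We neither assume nor prove that $\Cox(X)$ is finitely generated.

\subsection{Methodological contributions}

Three principles organize the proof.

\begin{enumerate}
\item \emph{Stable sections} play the role of multiplier ideals. They come from the work of Schwede \cite{Schwede} and Blickle--Schwede--Tucker \cite{BST}, and in mixed characteristic from \cite{BMP,TY}. Our Proposition \ref{P:lift} is a variant of the lifting theorem \cite[Theorem 7.2]{BMP}, and rests on Bhatt's vanishing theorem \cite{Bhatt}. We phrase it inside the function field of $X$, so that the total space never has to be resolved.
\item \emph{Siu's induction}, in the one-tower form due to P\u{a}un \cite{Paun}, extends all powers of a section after a fixed twist. We run it on an auxiliary model of $X$, and we use each step to shrink a base ideal. This is what allows us to treat flops and non-Cartier divisors without principalizing ideals.
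\item \emph{Global $F$-regularity} removes the twist. The Frobenius splittings are used only on $X$, and are never lifted.
\end{enumerate}

Some problems left open by this work are collected in Section \ref{sec:questions}.

\section{Linear systems on the special fiber}

In this section we set up notation, define stable sections, and give two ways of producing them.

\subsection{Basic definitions}

\begin{defn}
A \emph{family} consists of
\begin{enumerate}
\item a complete Noetherian local domain $(T,\fm)$ with $F$-finite residue field of characteristic $p>0$;
\item a nonzero element $t\in\fm$ with $p\in tT$;
\item a normal integral scheme $\cX$, projective and surjective over $\Spec T$, such that the divisor $X=V(t)\subset\cX$ is normal and integral.
\end{enumerate}
\end{defn}

The scheme $\cX$ in Theorem \ref{T:main} is a family, with $t$ a uniformizer. Indeed, $X$ is normal, so $\cX$ is normal along $X$, and every point of $\cX$ specializes to a point of $X$. Another example arises by taking $T$ to be a completed local ring of the target of a birational contraction.

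Fix a family. Let $d=\dim X$, so that $\dim\cX=d+1$. Let $\eta$ be the generic point of $X$ and $K$ its function field.

\begin{notation}
Divisors on $\cX$ are Weil divisors whose support does not contain $X$. Since $X$ is principal, every class has such a representative. The scheme $\cX$ is regular at the codimension one points of $X$, so a divisor $\cD$ has a restriction $\cD_X$. We view sections as rational functions, and write
\[\Lambda(\cD)\subset H^0(X,\cD_X)\subset K\]
for the image of $H^0(\cX,\cD)$. Thus $\Lambda(\cD)=H^0(\cX,\cD)/t$ and $\Lambda(\cD)\Lambda(\cD')\subset\Lambda(\cD+\cD')$.

Choose a rational section of $\omega_\cX$ that generates it at $\eta$, and let $K_\cX$ be its divisor. By adjunction it restricts to a rational section $\Omega$ of $\omega_X$, with divisor $K_X=(K_\cX)_X$.
\end{notation}

An \emph{alteration} of $X$ is a normal integral scheme with a projective, dominant, generically finite morphism to $X$. A \emph{model} is a birational alteration. On a model $Y$ we put $K_Y=\Div\Omega$. We compare $\bQ$-Cartier divisors on different models by pulling back to a common one.

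\begin{defn}
A \emph{system} is a nonzero finitely generated $T$-submodule $W\subset K$. On any model where the fractional ideal generated by $W$ is invertible, we write it as $\cO(M_W)$. The system is \emph{big} if the rational map $X\dashrightarrow\bP^n_T$ given by a set of generators is generically finite onto its image.
\end{defn}

We have $M_{fW}=M_W-\Div f$ and $M_{WW'}=M_W+M_{W'}$. If $W$ is big, then so is any system containing $fW$ for some $f\in K^\times$.

\subsection{Duality and Frobenius}

For an integral projective $T$-scheme $Z$ of dimension $e$, write $H^i_\fm(Z,-)$ for the cohomology of $R\Gamma_\fm R\Gamma(Z,-)$. Grothendieck duality and local duality identify the Matlis dual of the top cohomology of a coherent sheaf:
\begin{equation}\label{E:dual}
H^e_\fm(Z,\cF)^\vee=\Hom(\cF,\omega_Z).
\end{equation}
An alteration $h\colon Z\to X$ has a generically surjective trace map $\Tr\colon h_*\omega_Z\to\omega_X$, which is dual to pullback under \eqref{E:dual}.

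The ring $T/t$ is $F$-finite of characteristic $p$. Hence each alteration $Z$ has a Frobenius trace $\Phi_Z\colon F_*\omega_Z\to\omega_Z$, and these commute with the maps $\Tr$; see \cite[Section 2]{BST}. For a Cartier divisor $L$, the map $\Phi_Z$ sends sections of $\omega_Z(pL)$ to sections of $\omega_Z(L)$. Define $\Phi\colon K\to K$ by $\Phi(f)\Omega=\Phi_X(f\Omega)$.

By duality for Frobenius, the definition of \cite{SS} takes the following form.

\begin{defn}\label{D:Freg}
Let $\Delta$ be an effective $\bQ$-divisor on $X$. The pair $(X,\Delta)$ is \emph{globally $F$-regular} if for every effective divisor $C$ there are $q=p^e>1$ and $\sigma\in K$ such that
\[\Phi^e(\sigma)=1\qquad\text{and}\qquad\Div\sigma+(1-q)K_X\geq(q-1)\Delta+C.\]
\end{defn}

We recall the standard perturbation property \cite{SS}.

\begin{lem}\label{L:perturb}
If $(X,\Delta)$ is globally $F$-regular and $C$ is effective, then $(X,\Delta+\varepsilon C)$ is globally $F$-regular for all small rational $\varepsilon>0$.
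\end{lem}

\begin{proof}
Choose $(q_0,\sigma_0)$ for $C$. Given an effective divisor $C'$, choose $(q_1,\sigma_1)$ for $C'$. Put $q=q_0q_1=p^e$ and $\sigma=\sigma_0^{q_1}\sigma_1$. Then $\Phi^e(\sigma)=1$, and
\[\Div\sigma+(1-q)K_X\geq(q-1)\Delta+q_1C+C'.\]
So any $\varepsilon\leq1/q_0$ works.
\end{proof}

\subsection{Stable sections}

\begin{defn}
Let $M$ be a $\bQ$-Cartier $\bQ$-divisor on a model $Y$. An element $s\in K$ is \emph{$M$-stable} if
\[s\Omega\in\Tr H^0\bigl(Z,\omega_Z(h^*M)\bigr)\]
for every alteration $h\colon Z\to Y$ such that $h^*M$ is Cartier. The $M$-stable elements form a $T$-module $B(M)$.
\end{defn}

If the condition holds on one alteration, then it holds on every alteration below it on which $M$ is Cartier. Any two alterations are dominated by a third, and a $\bQ$-Cartier divisor becomes Cartier after extracting roots of finitely many local equations. It follows that $B(M)$ is unchanged by pullback to a higher model, and that
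\begin{equation}\label{E:formal}
B(M)\subset B(M')\text{ if }M\leq M',\qquad B(M-\Div f)=fB(M).
\end{equation}
Since Frobenius traces commute with $\Tr$, we also have
\begin{equation}\label{E:frob}
\Phi\bigl(B(pM)\bigr)\subset B(M).
\end{equation}

\subsubsection{Stability from global $F$-regularity}

\begin{lem}\label{L:global}
Suppose that $(X,\Delta)$ is globally $F$-regular, and let $Q$ be a $\bQ$-Cartier $\bQ$-divisor on $X$. If $s\in K^\times$ satisfies $\Div s+K_X+Q+\Delta\geq0$, then $s\in B(Q)$.
\end{lem}

\begin{proof}
By \eqref{E:formal} we may replace $Q$ by $Q+\Div s$ and assume that $s=1$. Let $h\colon Z\to X$ be an alteration with $h^*Q$ Cartier. Choose a rational section $\gamma$ of $\omega_Z$ with $\Tr\gamma=\Omega$. It lies in $H^0(Z,\omega_Z(h^*C_0))$ for some Cartier divisor $C_0$ on $X$.

Choose an effective divisor $C\geq C_0-Q$, and take $q=p^e$ and $\sigma$ as in Definition \ref{D:Freg}. Since $-K_X-\Delta\leq Q$, we have
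\[C_0-\Div\sigma\leq C_0+(q-1)Q-C\leq qQ.\]
The two outer terms are $\bQ$-Cartier, so the inequality between them pulls back to $Z$. Thus $\sigma\gamma$ is a section of $\omega_Z(qh^*Q)$. Then $\Phi_Z^e(\sigma\gamma)$ is a section of $\omega_Z(h^*Q)$, and its trace is $\Phi^e(\sigma)\Omega=\Omega$.
\end{proof}

\subsubsection{Stability from ampleness}

\begin{defn}
A model $Y$ is \emph{good} if its local rings are Gorenstein and strongly $F$-regular.
\end{defn}

A resolution is good, and so is $X$ itself if it is Gorenstein and globally $F$-regular. On a good model, $\Phi_Y^e$ locally generates $\Hom(F^e_*\cO_Y,\cO_Y)$ over $F^e_*\cO_Y$. Hence $\Phi_Y$ is surjective, and $\omega_Y$ has no proper nonzero coherent subsheaf preserved by $\Phi_Y$.

For the rest of this section, fix a good model $Y$ and an ample Cartier divisor $H$ on it.

\begin{lem}\label{L:ample}
Let $G$ be a Cartier divisor on $Y$ and put $L=G+nH$. For $n\gg0$ we have $H^0(Y,K_Y+L)\subset B(L)$.
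\end{lem}

\begin{proof}
Let $\cG$ be the kernel of $\Phi_Y$, and fix $n_1$ such that $H_1=G+n_1H$ is ample. Serre vanishing on $\bP(\cO(H)\oplus\cO(H_1))$ shows that $H^1(Y,\cG(aH+bH_1))=0$ whenever $a,b\geq0$ and $a+b$ is large. So for $n\gg0$ the divisor $L$ is ample and $H^1(Y,\cG(p^iL))=0$ for all $i\geq0$. For such $n$, the map
\[\Phi_Y^e\colon H^0(Y,\omega_Y(p^eL))\to H^0(Y,\omega_Y(L))\]
is surjective for all $e$.

Now let $h\colon Z\to Y$ be an alteration. The image of $\Tr\colon h_*\omega_Z\to\omega_Y$ is nonzero and preserved by $\Phi_Y$, so it is all of $\omega_Y$. By Serre vanishing, $H^0(Z,\omega_Z(p^eh^*L))$ surjects onto $H^0(Y,\omega_Y(p^eL))$ for large $e$. Since $\Phi^e_Y\circ\Tr=\Tr\circ\Phi^e_Z$, every section of $\omega_Y(L)$ is the trace of a section of $\omega_Z(h^*L)$.
\end{proof}

We also need a version with base conditions. For a nonzero ideal sheaf $\fa\subset\cO_Y$, let $E_\fa$ be the Cartier divisor that it cuts out on its normalized blowup. Define an ideal $\fa^\sharp$ by
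\[\fa^\sharp\omega_Y=\Phi_Y(\fa^p\omega_Y).\]
This is the first term in the description of the test ideal of $\fa$ given in \cite{BMS}. It contains $\fa$, because $\Phi_Y(f^p\omega_Y)=f\omega_Y$.

\begin{lem}\label{L:ideal}
Let $G$ be a Cartier divisor on $Y$ and put $L=G+nH$. For $n\gg0$ we have $H^0(Y,\fa^\sharp(K_Y+L))\subset B(L-E_\fa)$.
\end{lem}

\begin{proof}
Fix $a$ such that $\fa^p(aH)$ is generated by nonzero global sections $f_1,\dots,f_b$. Then $\Div f_i+aH\geq pE_\fa$. For $n\gg0$, Serre vanishing, Lemma \ref{L:ample} and \eqref{E:formal} give
\[H^0(Y,\fa^p(K_Y+pL))=\sum_if_iH^0(Y,K_Y+pL-aH)\subset\sum_if_iB(pL-aH)\subset B(pL-pE_\fa).\]
By Serre vanishing again, $\Phi$ maps the left side onto $H^0(Y,\fa^\sharp(K_Y+L))$ for $n\gg0$. Now apply \eqref{E:frob}.
\end{proof}

\begin{defn}
The \emph{level} $\ell(\fa)$ is the number of applications of $\sharp$ needed to turn $\fa$ into $\cO_Y$, or $\infty$ if this never happens.
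\end{defn}

\begin{lem}\label{L:level}
If $Y$ is regular and $V(\fa)$ has codimension at least $2$, then $\ell(\fa)$ is finite.
\end{lem}

\begin{proof}
By the ascending chain condition, it suffices to show that $\fa^\sharp\neq\fa$ when $\fa\neq\cO_Y$. Localize at a generic point of $V(\fa)$. We obtain a regular local ring $R$ with maximal ideal $\fp=(x_1,\dots,x_c)$, where $c=\dim R\geq2$, and $\fa$ is $\fp$-primary. Choose $f\notin\fa$ with $f\fp\subset\fa$.

The element $x=(x_1\cdots x_c)^{p-1}$ lies in $\fp^p$, since $c(p-1)\geq p$. Thus $f^px\in\fa^p$. On the other hand, $x\notin\fp^{[p]}$, so $x$ is part of a basis of $F_*R$ and $\Phi_Y(x\omega_R)=\omega_R$. Hence $f\in\fa^\sharp$.
\end{proof}

\section{Extending sections}\label{sec:ext}

The aim of this section is the following theorem, from which all of our results will be deduced.

\begin{thm}\label{T:ext}
Let $\cX$ be a family, let $\cL$ be a divisor on $\cX$, and put $\cD=mK_\cX+\cL$ with $m\geq1$. Let $V\subset\Lambda(r\cL)$ be a big system, for some $r\geq1$. Assume the following.
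\begin{enumerate}
\item There is a good model $Y$ on which $V\cO_Y=\fb(N)$, where $N$ is a Cartier divisor and $\fb$ is an ideal with $\ell(\fb)\leq rm$.
\item There is a Cartier divisor $L_0$ on $X$ with $\cO_X(L_0)\subset V\cO_X$, such that $(X,\frac1{rm}\Theta)$ is globally $F$-regular, where $\Theta=r\cL_X-L_0$.
\end{enumerate}
Then every $s\in H^0(X,\cD_X)$ with $s^r\in H^0(Y,rmK_Y+N)$ lies in $\Lambda(\cD)$.
\end{thm}

Note that $\Theta$ is effective, because $V\subset H^0(X,r\cL_X)$. The proof has three steps.
\begin{enumerate}
\item A section that is stable for a big system of extendable sections is itself extendable.
\item By iterating this on $Y$, all powers of $s^r$ extend after multiplication by one fixed function.
\item These extensions give a system for which $s$ is stable, by the $F$-regularity of $X$. The first step then applies once more.
\end{enumerate}

\subsection{Lifting stable sections}

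We use the following special case of Bhatt's theorem. It is valid in both equal and mixed characteristic.

\begin{thm}[{\cite{Bhatt}, \cite[Corollary 3.7]{BMP}}]\label{T:bhatt}
Let $\cY$ be an integral projective $T$-scheme and let $\cN$ be a big and semiample Cartier divisor on $\cY$. For $i<\dim\cY$, every class in $H^i_\fm(\cY,\cO(-\cN))$ vanishes after pullback along some finite surjective morphism from a normal integral scheme.
\end{thm}

We also use a consequence of Zariski's main theorem.

\begin{remark}\label{R:zmt}
If a proper morphism $\varphi$ is quasi-finite at a point $x$, then $\varphi^*\varphi_*\cG\to\cG$ is surjective at $x$ for every coherent sheaf $\cG$. Indeed, the first map in the Stein factorization is an isomorphism over a neighborhood of the image of $x$, and the second map is finite.
\end{remark}

\begin{notation}\label{N:graph}
Let $W\subset\Lambda(\cL)$ be a big system. Choose $f_0,\dots,f_n\in H^0(\cX,\cL)$ whose restrictions are nonzero and generate $W$. Let $\cY$ be the normalized graph of $(f_0:\dots:f_n)$, with projections $\mu\colon\cY\to\cX$ and $\varphi\colon\cY\to\bP^n_T$. Write $\sum f_i\cO_\cY=\cO(\cM)$, so that $\mu_*\cM\leq\cL$.

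The $f_i$ are units at $\eta$, so we may view $\eta$ as a point of $\cY$. The fiber of $\varphi$ through $\eta$ is contained in $V(t)$, which agrees with $X$ near $\eta$. Since $W$ is big, $\varphi$ is quasi-finite at $\eta$. In particular $\varphi$ is generically finite onto its image, and $\cM$ is big and globally generated.
\end{notation}

\begin{lem}\label{L:kodaira}
If $\Lambda(\cL)$ contains a big system and $\cA$ is a Cartier divisor on $\cX$, then $\Lambda(k\cL-\cA)\neq0$ for $k\gg0$.
\end{lem}

\begin{proof}
The sheaf $\varphi_*\cO(-\mu^*\cA)\otimes\cO(k)$ is globally generated for $k\gg0$. By Remark \ref{R:zmt}, some section of $\cO(k\cM-\mu^*\cA)$ is a unit at $\eta$. It belongs to $H^0(\cX,k\cL-\cA)$, since $\mu_*\cM\leq\cL$.
\end{proof}

\begin{prop}\label{P:lift}
Let $\cL$ be a divisor on $\cX$ and let $W\subset\Lambda(r\cL)$ be a big system. Then
\[B\bigl(\tfrac1rM_W\bigr)\subset\Lambda(K_\cX+\cL).\]
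\end{prop}

\begin{proof}
Put $\cF=\cO_\cX(-\cL)$. Multiplication by $t$ on $\cF$ gives an exact sequence
\[H^d_\fm(\cX,\cF)\to H^d_\fm(X,\cF/t\cF)\to H^{d+1}_\fm(\cX,\cF).\]
By \eqref{E:dual}, its Matlis dual is
\begin{equation}\label{E:obs}
H^0(\cX,K_\cX+\cL)\to\Hom(\cF/t\cF,\omega_X)\to H^d_\fm(\cX,\cF)^\vee,
\end{equation}
where the first arrow is restriction. Let $s\in B(\frac1rM_W)$. We will show that multiplication by $s\Omega$ belongs to the middle term and annihilates any given class $\xi\in H^d_\fm(\cX,\cF)$.

Apply Notation \ref{N:graph} to $W\subset\Lambda(r\cL)$. Let $\cY'\to\cY$ be a finite normal cover on which each $f_i$ has an $r$th root, and let $g\colon\cY'\to\cX$ be the composite. Then $\sum f_i^{1/r}\cO_{\cY'}=\cO(\cN)$ for a big and globally generated Cartier divisor $\cN$. If $a$ is a local section of $\cF$, then $a^rf_i$ is regular, and hence so is $af_i^{1/r}$. This gives an inclusion
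\[\cF\subset g_*\cO(-\cN).\]
Since $d<\dim\cY'$, Theorem \ref{T:bhatt} lets us enlarge $\cY'$ so that $\xi$ maps to zero in $H^d_\fm(\cY',\cO(-\cN))$.

Let $S\subset\cY'$ be the closure of a point above $\eta$. Choose an alteration $h\colon Z\to X$ that dominates both $S$ and a model on which $M_W$ is defined. The $f_i$ are units at the generic point of $S$. So $\cN$ pulls back to a Cartier divisor $N_Z$ on $Z$, and $rN_Z$ is the pullback of $M_W$. By stability, $s\Omega=\Tr\gamma$ for some $\gamma\in H^0(Z,\omega_Z(N_Z))$. Multiplication by $s\Omega$ is therefore the composite
\[\cF/t\cF\to h_*\cO_Z(-N_Z)\xrightarrow{\ \gamma\ }h_*\omega_Z\xrightarrow{\ \Tr\ }\omega_X.\]
In particular it lies in the middle term of \eqref{E:obs}. The resulting functional on $H^d_\fm(\cX,\cF)$ factors through
\[H^d_\fm(\cX,\cF)\to H^d_\fm(\cY',\cO(-\cN))\to H^d_\fm(Z,\cO(-N_Z)),\]
so it annihilates $\xi$. Since $\xi$ was arbitrary, $s$ extends by \eqref{E:obs}.
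\end{proof}

\subsection{Extension up to a twist}

This step makes no global assumption on $X$.

\begin{prop}\label{P:tower}
Let $\cD=mK_\cX+\cL$ with $m\geq1$, and let $V\subset\Lambda(\cL)$ be a system. Let $Y$ be a good model on which $V\cO_Y=\fb(N)$, with $N$ Cartier and $\ell(\fb)\leq m$. Then there are a Cartier divisor $\cA$ on $\cX$ and $u\in K^\times$ such that
\[us^k\in\Lambda(k\cD+\cA)\]
for all nonzero $s\in H^0(Y,mK_Y+N)$ and all $k\geq0$.
\end{prop}

\begin{proof}
Put $\fb_0=\fb$ and $\fb_{j+1}=\fb_j^\sharp$, so that $\fb_m=\cO_Y$. Let $A$ be a large multiple of an ample divisor on $Y$, and set
\[A_j=jK_Y+N+A,\qquad W_0=V\cdot H^0(Y,A),\qquad W_j=H^0(Y,\fb_j(A_j))\quad(1\leq j\leq m).\]
When the multiple is large enough, $A$ is very ample, and each $W_j$ is a big system that generates $\fb_j(A_j)$. Thus $M_{W_j}=A_j-E_{\fb_j}$. By Lemma \ref{L:ideal} we may also assume that
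\begin{equation}\label{E:step}
W_{j+1}\subset B(M_{W_j})\qquad(0\leq j<m).
\end{equation}

Lift a finite set of generators of $H^0(Y,A)$ to $\cO_{\cX,\eta}$. Choose an effective Cartier divisor $\cA$ that bounds the poles of these lifts and does not contain $X$. We claim that
\begin{equation}\label{E:ind}
s^kH^0(Y,A)\subset\Lambda(k\cD+\cA)
\end{equation}
for all $k\geq0$. For $k=0$ this holds by the choice of $\cA$.

Suppose that \eqref{E:ind} holds for $k$. Multiplying by $V$ gives the case $j=0$ of
\[s^kW_j\subset\Lambda(k\cD+jK_\cX+\cL+\cA).\]
By \eqref{E:formal} and \eqref{E:step} we have $s^kW_{j+1}\subset B(M_{s^kW_j})$. So Proposition \ref{P:lift}, with $r=1$, takes us from $j$ to $j+1$. At $j=m$ we obtain
\[s^kH^0(Y,mK_Y+N+A)\subset\Lambda((k+1)\cD+\cA).\]
The left side contains $s^{k+1}H^0(Y,A)$, which proves the claim. Any nonzero $u\in H^0(Y,A)$ now has the required property.
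\end{proof}

\subsection{Removing the twist}

\begin{proof}[Proof of Theorem \ref{T:ext}]
We may assume that $s\neq0$. Apply Proposition \ref{P:tower} to $r\cD=rmK_\cX+r\cL$ and the section $s^r$. We obtain $\cA$ and $u$ such that
\[us^{rk}\in\Lambda(rk\cD+\cA)\qquad\text{for all }k\geq0.\]
By Lemma \ref{L:kodaira}, there are $k_0$ and a nonzero $v\in\Lambda(k_0r\cL-\cA)$.

For $k>k_0$, put $R=rmk$ and consider the big system
\[W=uv\,s^{(m-1)rk}\,V^{k-k_0}.\]
Since $(m-1)\cD+\cL=m(\cD-K_\cX)$, we have
\[W\subset\Lambda\bigl((m-1)rk\cD+rk\cL\bigr)=\Lambda\bigl(R(\cD-K_\cX)\bigr).\]
By Proposition \ref{P:lift}, it is enough to show that $s\in B(\frac1RM_W)$ for some $k$.

Hypothesis (2) gives $M_V\geq L_0$. Hence $\frac1RM_W\geq Q$, where $Q$ is the $\bQ$-Cartier divisor on $X$ defined by
\[Q=-\frac{m-1}{m}\Div s+\frac1{rm}L_0-\frac1R\bigl(\Div(uv)+k_0L_0\bigr).\]
Choose an effective divisor $C\geq\Div(uv)+k_0L_0$, independently of $k$. Then
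\[\Div s+K_X+Q+\Bigl(\frac1{rm}\Theta+\frac1RC\Bigr)\ \geq\ \frac1m\bigl(\Div s+mK_X+\cL_X\bigr)\ \geq\ 0.\]
For $k\gg0$, the pair $(X,\frac1{rm}\Theta+\frac1RC)$ is globally $F$-regular by Lemma \ref{L:perturb}. Lemma \ref{L:global} now shows that $s\in B(Q)\subset B(\frac1RM_W)$.
\end{proof}

\section{Comparing the fibers}\label{sec:comp}

In Section \ref{sec:adjoint} we apply Theorem \ref{T:ext} to adjoint divisors. In Section \ref{sec:fano} we pass to arbitrary divisors and prove Theorem \ref{T:main}. In Section \ref{sec:cox} we prove Theorem \ref{T:cox}.

\subsection{Adjoint divisors}\label{sec:adjoint}

\begin{prop}\label{P:adjoint}
Let $\cX$ be a family with $X$ globally $F$-regular. Suppose that $X$ is Gorenstein, or that $X$ is canonical and admits a resolution. Let $\cH$ be a Cartier divisor on $\cX$ such that, for some $r\geq1$, the divisor $r\cH$ is globally generated and $\Lambda(r\cH)$ is big. Then
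\[\Lambda(mK_\cX+\cH)=H^0(X,mK_X+\cH_X)\qquad\text{for all }m\geq1.\]
\end{prop}

\begin{proof}
Let $\pi\colon Y\to X$ be the identity in the first case and a resolution in the second. Take $\cL=\cH$ and $V=\Lambda(r\cH)$, which generates $\cO_X(r\cH_X)$. The hypotheses of Theorem \ref{T:ext} hold with
\[\fb=\cO_Y,\qquad N=r\pi^*\cH_X,\qquad L_0=r\cH_X,\qquad\Theta=0.\]
Since $K_Y\geq\pi^*K_X$, every section $s$ of $mK_X+\cH_X$ satisfies $s^r\in H^0(Y,rmK_Y+N)$.
\end{proof}

\subsection{Arbitrary divisors}\label{sec:fano}

\begin{prop}\label{P:all}
Let $\cX$ be a family such that $X$ is globally $F$-regular, is terminal, and admits a resolution. Suppose that $-aK_\cX$ is Cartier and globally generated for some $a\geq1$. Suppose also that the associated morphism $\varphi\colon\cX\to\bP^n_T$ is quasi-finite at every point of $X$ of codimension at most one in $X$. Then $\Lambda(\cD)=H^0(X,\cD_X)$ for every divisor $\cD$ on $\cX$.
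\end{prop}

\begin{proof}
Let $\cG$ be the image of $\varphi^*\varphi_*\cO(\cD)\to\cO(\cD)$, and let $\cF\subset\cO_X(\cD_X)$ be the image of $\cG$ under restriction. By Remark \ref{R:zmt}, $\cF$ agrees with $\cO_X(\cD_X)$ in codimension one.

Let $\pi\colon Y\to X$ be a resolution. Since $Y$ is regular, we can write $\cF\cO_Y=\fb(N_0)$, with $N_0$ Cartier and $V(\fb)$ of codimension at least $2$. Then $\pi_*N_0=\cD_X$, and $\ell(\fb)$ is finite by Lemma \ref{L:level}. Choose a Cartier divisor $L$ on $X$ with $\cO_X(L)\subset\cF$, and put $\Theta=\cD_X-L$.

Let $m$ be a large multiple of $a$, and put $\cL=\cD-mK_\cX$ and $V=\Lambda(\cL)$. The sheaf $\varphi_*\cO(\cL)$ is globally generated, so $V\cO_X=\cF(-mK_X)$. The system $V$ is big, because it contains the product of the nonzero module $\Lambda(\cL+aK_\cX)$ and the big system $\Lambda(-aK_\cX)$. Take
\[r=1,\qquad N=N_0-m\pi^*K_X,\qquad L_0=L-mK_X.\]
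Neither $\fb$ nor $\Theta=\cL_X-L_0$ depends on $m$. Using Lemma \ref{L:perturb}, we see that both hypotheses of Theorem \ref{T:ext} hold for large $m$.

Finally, let $s\in H^0(X,\cD_X)$ be nonzero. On $Y$ we have
\[\Div s+mK_Y+N=(\Div s+N_0)+m(K_Y-\pi^*K_X).\]
The first summand can be negative only along exceptional divisors. Since $X$ is terminal, $K_Y-\pi^*K_X$ is effective and contains all of these. So the sum is effective for large $m$, and Theorem \ref{T:ext} shows that $s$ extends.
\end{proof}

\begin{cor}\label{C:flip}
Let $\cD=K_\cX+\cH$ in the situation of Proposition \ref{P:adjoint}, or let $\cD$ be any divisor in the situation of Proposition \ref{P:all}. If $\bigoplus_nH^0(X,n\cD_X)$ is a finitely generated $T$-algebra, then so is $\bigoplus_nH^0(\cX,n\cD)$, and the first ring is the quotient of the second by $t$.
\end{cor}

\begin{proof}
The statement about the quotient follows from the two propositions. Each graded piece of the second ring is a finite $T$-module. So lifts of homogeneous generators of the first ring generate the second, by Nakayama's lemma.
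\end{proof}

When $X$ is birational to its image in $\Spec T$, we may take $\cH=0$. Thus, under these hypotheses, if a flip or flop of $X$ exists, then the corresponding relative ample model of $\cX$ exists and has it as special fiber.

\begin{proof}[Proof of Theorem \ref{T:main}]
Part (1) is a case of Proposition \ref{P:adjoint}.

In part (2), the scheme $\cX$ is Gorenstein and $-K_\cX$ is ample. Hence $\cD-mK_\cX$ is ample for large $m$, and part (1) applies.

For part (3), choose $a$ such that $-aK_X$ is Cartier and defines the given morphism. Apply part (1) with $m=a$ and with $\cH$ so ample that $aK_X+\cH_X$ is globally generated. This shows that $\cO(aK_\cX)/t\cong\cO(aK_X)$, so $aK_\cX$ is Cartier by Nakayama's lemma.

Nef line bundles on a globally $F$-regular projective variety have no higher cohomology \cite[Section 4]{Smith}. Hence all sections of $-aK_X$ extend, and $-aK_\cX$ is globally generated. The fibers of the associated morphism that meet $X$ are contained in $X$. The morphism is therefore quasi-finite at the points of $X$ of codimension at most one, and Proposition \ref{P:all} applies.
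\end{proof}

\begin{remark}
Smallness cannot be dropped from part (3). The Hirzebruch surface $\mathbf F_2$ is globally $F$-regular and deforms to $\bP^1\times\bP^1$, and its negative section does not deform with it.

Nor can terminal be weakened to canonical. Let $\cX\subset\bP^3_T$ be the quadric $xy=z(z-tw)$, and let $\cD$ be twice the divisor $x=z=0$. Then $h^0(\cD)$ is $3$ on the generic fiber and $4$ on the special fiber.
\end{remark}

\subsection{Cox rings}\label{sec:cox}

Let $X$ be a smooth Frobenius split Fano variety of dimension $d$ over an algebraically closed field $k$. Then $X$ is globally $F$-regular, and $H^i(X,\cO_X)=0$ for $i>0$ \cite{Smith}.

Petrov \cite{Petrov} proved that a smooth projective Frobenius split variety satisfies $H^i(X,\Omega^j_X\otimes A)=0$ for $A$ ample and $i+j>d$. In particular
\[H^2(X,T_X)=H^2(X,\Omega_X^{d-1}\otimes\omega_X^{-1})=0.\]
So $X$ lifts formally over $W(k)$, and the ample anticanonical bundle makes the lift algebraic. Thus the scheme $\cX$ in Theorem \ref{T:cox} exists.

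\begin{proof}[Proof of Theorem \ref{T:cox}]
Let $T$ be the ring of integers in a finite extension of the fraction field of $W(k)$. Since $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, restriction identifies $\Pic\cX_T$ with $\Pic X$. Since $\cX_T$ is regular and its special fiber is prime and principal, restriction also identifies $\Pic\cX_T$ with the Picard group of the generic fiber. Passing to the limit over $T$ gives $\Pic X=\Pic\cX=\Pic X'$. This group is free of finite rank, because $X'$ is a smooth Fano variety in characteristic zero. We define all three Cox rings using one basis of $\Pic\cX$.

Each graded piece of $\Cox(\cX)$ is a free $W(k)$-module. Its formation commutes with passage to $X'$ by flat base change, and with passage to $X$ by Theorem \ref{T:main}(2). This proves (1). Part (3) follows by Nakayama's lemma, as in Corollary \ref{C:flip}.

For (2), we now know that $h^0(X,L)=h^0(X',L)$ for every class $L$. So $X$ and $X'$ have the same effective classes. An effective class $L$ has a fixed component if and only if $h^0(L-E)=h^0(L)$ for some nonzero effective class $E$. So they also have the same movable classes.

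The ring $\Cox(X')$ is finitely generated \cite[Corollary 1.3.2]{BCHM}. Hence the cones spanned by the effective and by the movable classes are rational polyhedral, and in particular closed. Finally, $\Pic X$ injects into $N^1(X)$, since it is torsion-free and $\Pic^0X=0$. A pseudoeffective line bundle is therefore a nonnegative rational combination of effective classes, and some power of it has a nonzero section.
\end{proof}

\section{Questions}\label{sec:questions}

We end with three problems that our methods do not reach.

\begin{question}
Can the resolutions be removed from Theorem \ref{T:main}?
\end{question}
They are used to obtain a model with invertible canonical sheaf on which the ideals $\fb_j$ reach the unit ideal. Alterations suffice everywhere else. Their canonical divisors contain ramification, however, and we do not see how to run the induction on them.

\begin{question}
Does Theorem \ref{T:cox} hold for quasi-$F$-split Fano varieties?
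\end{question}
These varieties also lift, by \cite{Petrov}, and Proposition \ref{P:tower} applies to them. What is missing is a substitute for Lemma \ref{L:global}.

\begin{question}
Does every globally $F$-regular projective variety have a lift to characteristic zero on which all of its effective divisors lift?
\end{question}
The surface $\mathbf F_2$ shows that such a lift has to be chosen with care. For Gorenstein Fano varieties, Theorem \ref{T:main} shows that any lift works for Cartier divisors, so there the problem is to construct a lift at all.

\end{document}
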